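\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\di}{\mathsf{d}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Two-term heat trace asymptotics on RCD spaces]{Two-term asymptotics for heat traces on noncollapsed spaces with Ricci curvature bounded below}
\author{Claude}
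\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the second term in the small-time expansion of the Neumann and Dirichlet heat traces on an arbitrary compact noncollapsed $\RCD(K,n)$ space. It is the classical multiple of the Hausdorff measure of the boundary, and the error is uniform under bounds on curvature, diameter and volume. In particular, the spectrum detects whether such a space has a boundary. The same argument identifies the metric measure boundary of every noncollapsed $\RCD$ space, which Bru\`e, Mondino and Semola had done under an additional doubling hypothesis.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Results on the heat trace}

Let $n\geq2$ and let $(X,\di)$ be a metric space which, equipped with the Hausdorff measure $\m=\Haus^n$, satisfies the $\RCD(K,n)$ condition. Such spaces are called \emph{noncollapsed} \cite{DPG}. Examples are convex bodies, manifolds with convex boundary and a lower Ricci bound, noncollapsed limits of such manifolds, and Alexandrov spaces. The \emph{boundary} $\partial X$ is the closure of the set of points at which the half-space $\R^n_+$ is a tangent cone. We put
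\[
\sigma:=\Haus^{n-1}|_{\partial X}\,,\qquad \rho(x):=\di(x,\partial X)\,,
\]
with $\rho=\infty$ if the boundary is empty.

Let $\Delta^+$ be the Laplacian generated by the Cheeger energy. On a convex body this is the Neumann Laplacian. Let $\Delta^-$ be the Dirichlet Laplacian of the open set $X\setminus\partial X$. If $X$ is compact, both operators have discrete spectrum, and we are concerned with the behavior of $\Tr e^{t\Delta^\pm}$ for small $t$. The leading term is given by Weyl's law, which in this setting is due to Ambrosio, Honda and Tewodrose and to Zhang and Zhu.

\begin{theorem}[\cite{AHT,ZZ}]\label{thm:weyl}
If $X$ is a compact noncollapsed $\RCD(K,n)$ space, then $(4\pi t)^{n/2}\Tr e^{t\Delta^+}\to\Haus^n(X)$ as $t\to0$.
\end{theorem}

On a smooth manifold the next term is proportional to the area of the boundary \cite{Kac,McKS}. Brown \cite{Brown} proved that this remains true on Euclidean Lipschitz domains. For the Neumann Laplacian on convex domains, Frank and Larson \cite{FL} obtained a remainder with a power gain that depends only on perimeter and inradius. In these results the metric is smooth in the interior, so only the boundary can contribute at relative order $\sqrt t$. An $\RCD$ space, on the other hand, may have a dense set of singular points and no smooth part at all.

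Our main result shows that the classical formula survives. We normalize $K=-(n-1)$, which can always be achieved by scaling.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $D,v,\eps>0$. There is $t_0=t_0(n,D,v,\eps)>0$ such that, for every noncollapsed $\RCD(-(n-1),n)$ space $X$ with diameter at most $D$ and $\Haus^n(X)\geq v$, and for all $0<t\leq t_0$,
\[
\biggl|(4\pi t)^{n/2}\Tr e^{t\Delta^\pm}-\Haus^n(X)\mp\frac{\sqrt{\pi t}}2\,\Haus^{n-1}(\partial X)\biggr|\leq\eps\sqrt t\,.
\]
\end{theorem}

\begin{corollary}\label{cor:hear}
On a compact noncollapsed $\RCD$ space of dimension $n\geq2$, the spectrum of $\Delta^+$ determines $\Haus^{n-1}(\partial X)$, and so does the spectrum of $\Delta^-$. In particular, a space with boundary is never isospectral to a space without boundary.
\end{corollary}

Theorem~\ref{thm:main} adds a second term to Theorem~\ref{thm:weyl} and makes the convergence uniform in the space. We do not obtain a rate in $\eps$, so for convex bodies the remainder in \cite{FL} is better than ours. We also make no assertion about a second term for the eigenvalue counting function.

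\subsection{Results on the volume of small balls}

A closely related question was raised by Kapovitch, Lytchak and Petrunin \cite{KLP}. With $\omega_n$ the volume of the unit ball of $\R^n$, they considered the signed measures
\[
\mu_r:=\frac1r\Bigl(1-\frac{\m(B_r(\cdot))}{\omega_nr^n}\Bigr)\,\m
\]
and called their weak limit as $r\to0$, if it exists, the \emph{metric measure boundary}. Bru\`e, Mondino and Semola \cite{BMS} proved that it vanishes on noncollapsed $\RCD$ spaces without boundary. For Alexandrov spaces, and for noncollapsed limits of manifolds with convex boundary, they showed that it is a dimensional multiple of $\sigma$.

For general $\RCD$ spaces with boundary their argument needs the extra hypothesis that the double of $X$ is again an $\RCD$ space \cite[Section 6]{BMS}. That this always holds is part of a conjecture of Kapovitch, Ketterer and Sturm \cite{KKS}; see \cite{Double} for its recent status. We remove the hypothesis.

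\begin{theorem}\label{thm:mm}
Let $X$ be a noncollapsed $\RCD(-(n-1),n)$ space, $n\geq 2$, not necessarily compact. If $\m(B_1(o))\geq v$, then $|\mu_r|(B_1(o))\leq C(n,v)$ for all $0<r\leq1$. Moreover,
\[
\mu_r\to\frac{\omega_{n-1}}{(n+1)\,\omega_n}\,\sigma\qquad\text{as }r\to0
\]
in duality with $C_c(X)$.
\end{theorem}

Note that doubling would not give Theorem~\ref{thm:main} directly. The heat trace of the double is $\Tr e^{t\Delta^+}+\Tr e^{t\Delta^-}$, and in this sum the boundary terms cancel.

\subsection{Results for the heat kernel}

Both theorems follow from an approximation by the half-space in $L^1$. Let $p^\pm_t$ be the heat kernel of $\Delta^\pm$, and write $p_t=p_t^+$. We treat three pairs $(Q,F)$ simultaneously:
\begin{align*}
Q^\pm_r(x)&:=(4\pi r^2)^{n/2}p^\pm_{r^2}(x,x)-1\,, & F^\pm(a)&:=\pm e^{-a^2}\,,\\
Q^0_r(x)&:=1-\frac{\m(B_r(x))}{\omega_nr^n}\,, & F^0(a)&:=\frac{|\{y\in\R^n:|y|<1,\ y_n>a\}|}{\omega_n}\,.
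\end{align*}
We set $F(\infty)=0$. In each case $|F(a)|\leq e^{-a^2/6}$, and $Q_r=F(\rho/r)$ if $X=\R^n_+$ or $X=\R^n$.

Let $\X(n,v)$ be the class of pointed noncollapsed $\RCD(-(n-1),n)$ spaces $(X,o)$ with $\m(B_1(o))\geq v$.

\begin{theorem}\label{thm:L1}
For $n\geq2$ and $v,\eps>0$ there is $r_0>0$ such that, for all $(X,o)\in\X(n,v)$, all $0<r\leq r_0$ and each of the three pairs $(Q,F)$,
\[
\int_{B_1(o)}\bigl|Q_r-F(\rho/r)\bigr|\,d\m\leq\eps r\,.
\]
\end{theorem}

The second ingredient converts integrals over the boundary layer into integrals against $\sigma$.

\begin{theorem}\label{thm:tube}
For $n\geq2$ and $v,\eps>0$ there is $r_0>0$ such that, for all $(X,o)\in\X(n,v)$, all $0<r\leq r_0$, each of the three profiles $F$, and every $1$-Lipschitz function $\varphi$ with $|\varphi|\leq1$ and support in $B_1(o)$,
\[
\biggl|\frac1r\int\varphi\,F(\rho/r)\,d\m-\int_0^\infty F(a)\,da\int\varphi\,d\sigma\biggr|\leq\eps\,.
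\]
\end{theorem}

As in \cite{Brown}, we split the space into a bulk, a good part of the boundary layer, and a small bad set. The good and bad parts are handled with the boundary regularity theory of Bru\`e, Naber and Semola \cite{BNS} and with the quantitative stratification of Cheeger and Naber \cite{CN}, extended to $\RCD$ spaces in \cite{ABS}.

The main difficulty lies in the bulk. On an almost Euclidean ball of radius $s$, the effective estimate of \cite{BMS} reads $\int|Q^0_r|\lesssim s^{n-1}r$. This is borderline: summed over the dyadic distances to the boundary, it loses a factor $\log(1/r)$. We prove instead the bound $s^{n-3/2}r^{3/2}$, which is summable. To this end we control $Q_r$ by the Nash entropy of the heat kernel, and we estimate the entropy by a Cram\'er--Rao inequality in harmonic coordinates. The first-order errors cancel after integration because the heat kernel is symmetric. The exponent $3/2$ is chosen for convenience.

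Several of these ingredients have antecedents. The link between heat kernel entropy and volume ratios goes back to Ni \cite{Ni}; see also \cite{CK} for a recent use of Fisher information in Ricci flow. Symmetrization of deviation measures appears in \cite{KLP}. The use of harmonic splitting maps for volume estimates, and the iteration on a set of small Hausdorff content, are taken from \cite{BNS,BMS}.

The known facts that we use are collected as (A1)--(A7) in the appendix. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $v$.

\section{The heat trace and the metric measure boundary}

In this section we take Theorems~\ref{thm:L1} and~\ref{thm:tube} for granted. Together they give
\begin{equation}\label{eq:local}
\biggl|\frac1r\int\varphi\,Q_r\,d\m-\overline F\int\varphi\,d\sigma\biggr|\leq2\eps\qquad\text{for }0<r\leq r_0(n,v,\eps)\,,
\end{equation}
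with $\varphi$ as in Theorem~\ref{thm:tube} and $\overline F:=\int_0^\infty F$. The constants are
\[
\overline{F^\pm}=\pm\frac{\sqrt\pi}2\,,\qquad
\overline{F^0}=\frac{\omega_{n-1}}{\omega_n}\int_0^1a\,(1-a^2)^{(n-1)/2}\,da=\frac{\omega_{n-1}}{(n+1)\,\omega_n}\,.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the Bishop--Gromov inequality, $\m(B_1(o))\geq c(n,D)v$ for all $o\in X$. Moreover, $X$ carries a partition of unity by at most $C(n,D)$ functions, each of which is $C(n)$-Lipschitz and supported in a unit ball. Since
\[
(4\pi t)^{n/2}\Tr e^{t\Delta^\pm}-\m(X)=\int Q^\pm_{\sqrt t}\,d\m\,,
\]
it suffices to sum \eqref{eq:local} over this partition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hear}]
By Theorem~\ref{thm:main}, either heat trace determines successively $n$, $\m(X)$ and $\sigma(X)$. By (A6), $\sigma(X)>0$ if and only if $\partial X\neq\emptyset$.
\end{proof}

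\begin{proof}[Proof of Theorem~\ref{thm:mm}]
We have $\mu_r=r^{-1}Q^0_r\,\m$. For $r\leq r_0(n,v,1)$ the bound on $|\mu_r|(B_1(o))$ follows from Theorem~\ref{thm:L1} and the tube estimate in (A6). For larger $r$ it is trivial, because $Q^0_r$ is bounded. By \eqref{eq:local} and a partition of unity, $\mu_r$ converges to $\overline{F^0}\sigma$ when tested against compactly supported Lipschitz functions. The local bound on $|\mu_r|$ extends this to $C_c(X)$.
\end{proof}

\section{First bounds on the heat kernel}

We introduce a nonnegative quantity that controls all three functions $Q$ away from the boundary. It is built from a lower bound of Cheeger--Yau type \cite{CY}. With the constant $A=A(n)$ from (A4), put
\[
q_t(a):=(4\pi t)^{-n/2}\exp\Bigl(-At-e^{At}\frac{a^2}{4t}\Bigr).
\]

\begin{lemma}\label{lem:CY}
For all $x,y\in X$ and $0<t\leq1$ we have $p_t(x,y)\geq q_t(\di(x,y))$.
\end{lemma}

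\begin{proof}
Suppose first that the tangent cone at $x$ is $\R^n$. Then $(4\pi s)^{n/2}p_s(x,x)\to1$ as $s\to0$, by the convergence of heat kernels. Take $z=x$ in the Harnack inequality \eqref{eq:harnack} and let $s\to0$. Such points $x$ are dense, so the general case follows by continuity.
\end{proof}

For $0<r\leq1$ we define
\[
\Gamma_r(x):=1-\int q_{r^2/2}(\di(x,y))\,d\m(y)\,.
\]
Since $p_t(x,\cdot)$ is a probability density, Lemma~\ref{lem:CY} shows that $0\leq\Gamma_r\leq1$.

\begin{lemma}\label{lem:Q}
Let $(X,o)\in\X(n,v)$, $x\in B_3(o)$ and $0<r\leq1$. Then
\[
|Q^+_r(x)|+|Q^0_r(x)|\leq C\bigl(\Gamma_r(x)+r^2\bigr)
\]
and, if $x\notin\partial X$,
\[
|Q^+_r(x)-Q^-_r(x)|\leq Ce^{-\rho(x)^2/(6r^2)}\,.
\]
In particular, all three functions $Q_r$ are bounded by $C$ on $B_3(o)\setminus\partial X$.
\end{lemma}

\begin{proof}
Put $t=r^2/2$. We use the model volume $V(s)$ and the deficit $\D(x,s)$ from (A1). For $k=1,2$ the layer cake formula gives
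\begin{equation}\label{eq:layer}
\int q_t(\di(x,y))^k\,d\m(y)=\int_0^\infty\bigl(1-\D(x,s)\bigr)V(s)\,|(q_t^k)'(s)|\,ds\,.
\end{equation}
Since $V(s)=\omega_ns^n(1+O(s^2e^{ns}))$, we have
\[
\int_0^\infty V|q_t'|\,ds=1+O(t)\,,\qquad\int_0^\infty V|(q_t^2)'|\,ds=(8\pi t)^{-n/2}(1+O(t))\,.
\]

Take $k=1$. As $\D(x,\cdot)$ is nonnegative and nondecreasing,
\[
\Gamma_r(x)\geq\D(x,r)\int_r^\infty V|q_t'|\,ds-Ct\geq c\,\D(x,r)-Ct\,.
\]
This bounds $Q^0_r(x)=\D(x,r)+O(r^2)$.

Next abbreviate $p=p_t(x,\cdot)$ and $q=q_t(\di(x,\cdot))$. By \eqref{eq:layer} with $k=2$, Lemma~\ref{lem:CY} and the bound $p\leq Ct^{-n/2}$,
\[
p_{2t}(x,x)=\int q^2\,d\m+\int(p-q)(p+q)\,d\m\leq(8\pi t)^{-n/2}\bigl(1+Ct+C\Gamma_r(x)\bigr).
\]
Also $p_{2t}(x,x)\geq q_{2t}(0)\geq(8\pi t)^{-n/2}(1-Ct)$. This bounds $Q^+_r$.

The last inequality is trivial if $\rho(x)\leq r$, since $0\leq p^-\leq p$. If $\rho(x)>r$, then (A5) with $w=0$ and the Gaussian bound give
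\[
p_{r^2}(x,x)-p^-_{r^2}(x,x)\leq C\sup_{0<\tau\leq r^2}\tau^{-n/2}e^{-\rho(x)^2/(5\tau)}\leq Cr^{-n}e^{-\rho(x)^2/(6r^2)}\,.\qedhere
\]
\end{proof}

We estimate $\Gamma_r$ in terms of the Nash entropy and the Fisher information,
\begin{align*}
\Ent_t(x)&:=\int p_t(x,y)\log\bigl((4\pi et)^{n/2}p_t(x,y)\bigr)\,d\m(y)\,,\\
I_t(x)&:=\int\frac{|\nabla_yp_t(x,y)|^2}{p_t(x,y)}\,d\m(y)\,.
\end{align*}
In $\R^n$ one has $\Ent_t=0$ and $tI_t=n/2$. Both $\Ent_t$ and $tI_t$ are invariant under the scaling $(\di,t)\mapsto(\di/s,t/s^2)$. By (A4),
\begin{equation}\label{eq:ode}
\partial_t\Ent_t=\frac1t\Bigl(\frac n2-tI_t\Bigr).
\end{equation}

\begin{lemma}\label{lem:entropy}
For $x\in X$ and $0<r\leq1$ we have $\Gamma_r(x)\leq\Ent_{r^2/2}(x)+C(n)r^2$.
\end{lemma}

\begin{proof}
With $t$, $p$ and $q$ as in the previous proof, Jensen's inequality gives
\begin{align*}
\Gamma_r(x)&\leq-\log\int q\,d\m\leq\int p\log\frac pq\,d\m\\
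&=\Ent_t(x)-\frac n2+At+\frac{e^{At}}{4t}\int p\,\di(x,\cdot)^2\,d\m\,.
\end{align*}
The last integral is at most $2nt+C(n)t^2$ by \eqref{eq:moment}.
\end{proof}

\section{An integrated bound in the bulk}

In this section all constants depend only on $n$. We fix a small $\delta=\delta(n)\in(0,1/4)$, to be chosen in the proof of Proposition~\ref{prop:bulk}. We also fix $s_0\in(0,\delta]$ so small that $V(20s)\leq(1+\delta/2)\,\omega_n(20s)^n$ for all $s\leq s_0$.

\begin{definition}
A ball $B_s(z)$ is \emph{flat} if $s\leq s_0$ and $\D(y,20s)\leq\delta$ for all $y\in B_{2s}(z)$.
\end{definition}

The following properties are immediate from (A1). If $B_s(z)$ is flat, then $\rho(z)\geq s$, and every smaller concentric ball is flat. Moreover,
\begin{equation}\label{eq:hered}
B_s(z)\text{ flat},\ \ x\in B_s(z),\ \ s'\leq s/2\quad\Longrightarrow\quad B_{s'}(x)\text{ flat}.
\end{equation}

\begin{proposition}\label{prop:bulk}
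If $B_s(z)$ is flat, then for all $0<r\leq1$,
\[
\int_{B_s(z)}\Gamma_r\,d\m\leq Cs^{n-3/2}r^{3/2}\,.
\]
\end{proposition}

\subsection{The entropy in harmonic coordinates}

We first prove a bound of order $t$ on the set where a harmonic chart is nondegenerate. For a map $u=(u_1,\dots,u_n)$ we denote by $g=(\nabla u_i\cdot\nabla u_j)_{i,j}$ its Gram matrix, and $|g|$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:CR}
Let $X$ be a noncollapsed $\RCD(-(n-1),n)$ space with $\m(B_1(z))\geq c$. Let $u\colon B_4(z)\to\R^n$ be harmonic, with $|\nabla u|\leq C$ and $\int_{B_4(z)}|\nabla g|^2\,d\m\leq C$. Then there is a function $0\leq\phi\leq1$, supported in $B_2(z)$ and equal to $1$ on $B_1(z)\cap\{|g-\mathrm{Id}|\leq1/4\}$, such that
\[
\int\phi\,\Ent_t\,d\m\leq Ct\qquad\text{for all }0<t\leq1\,.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ and $\chi$ be Lipschitz cutoff functions with values in $[0,1]$. We require that $\zeta=1$ on $B_3(z)$, with support in $B_{7/2}(z)$, and that $\chi=1$ on $B_1(z)$, with support in $B_2(z)$. Put
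\[
\tilde u:=\zeta\,(u-u(z))\,,\qquad\tilde g:=\zeta g\,,
\]
extended by zero. Then $\tilde u$ is $C$-Lipschitz on $X$, and $\tilde g$ has norm at most $C$ in $L^\infty\cap W^{1,2}(X)$.

Let $\psi$ be a smooth cutoff function on symmetric matrices which equals $1$ on $\{|M-\mathrm{Id}|\leq1/4\}$ and is supported in $\{|M-\mathrm{Id}|\leq1/2\}$. We set $\phi:=\chi\,\psi(\tilde g)$. Where $\phi(x)\neq0$ we put $H_x:=g(x)^{-1}$, a matrix of norm at most $C$. The Gaussian bounds imply that
\begin{equation}\label{eq:tail}
\int_{X\setminus B_3(z)}\bigl(p_t(x,\cdot)+|\nabla p_t(x,\cdot)|\bigr)\,d\m\leq Ct^2\qquad\text{for }x\in B_2(z)\,,\ 0<t\leq1\,.
\end{equation}

\medskip\noindent\emph{Step 1. A Cram\'er--Rao inequality.}
Fix $x$ with $\phi(x)\neq0$. Abbreviate $H=H_x$, $p=p_t(x,\cdot)$, $w=u-u(x)$ and $\tilde w=\tilde u-\tilde u(x)$, and consider the vector field
\[
Y:=\zeta\sum_{i,j}H_{ij}\,w_i\nabla u_j\,.
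\]
Testing the equation $\Delta u_j=0$ with $\zeta w_ip$ and using \eqref{eq:tail}, we find
\begin{equation}\label{eq:div}
\int\nabla p\cdot Y\,d\m=-\int p\tr(H\tilde g)\,d\m+O(t^2)\,.
\end{equation}
On $B_3(z)$ we have $|Y|^2=\tilde w\cdot H\tilde gH\tilde w$. Expanding the inequality $0\leq t\int p\,|\nabla\log p+Y/(2t)|^2\,d\m$ therefore gives
\begin{equation}\label{eq:CR}
tI_t(x)\geq\int p\tr(H\tilde g)\,d\m-\frac1{4t}\int p\,\tilde w\cdot H\tilde gH\tilde w\,d\m-Ct\,.
\end{equation}

The Lipschitz function $f:=\zeta\,w\cdot Hw$ vanishes at $x$ and satisfies $\nabla f=2Y+(w\cdot Hw)\nabla\zeta$. By \eqref{eq:tail} and \eqref{eq:div},
\[
\frac d{dt}\int pf\,d\m=-\int\nabla p\cdot\nabla f\,d\m=2\int p\tr(H\tilde g)\,d\m+O(t^2)\,.
\]
Put $G(x,y):=\tilde g(y)-\tilde g(x)$ and
\begin{align*}
a_t(x)&:=\int p_t(x,y)\tr\bigl(H_xG(x,y)\bigr)\,d\m(y)\,,\\
b_t(x)&:=\frac1t\int p_t(x,y)\,\tilde w(y)\cdot H_xG(x,y)H_x\tilde w(y)\,d\m(y)\,.
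\end{align*}
Then $\int p\tr(H\tilde g)\,d\m=n+a_t(x)$. Integrating in time and using \eqref{eq:tail} once more,
\[
\int p\,\tilde w\cdot H\tilde gH\tilde w\,d\m=2nt+2\int_0^ta_\tau(x)\,d\tau+t\,b_t(x)+O(t^2)\,.
\]
Inserting these two identities into \eqref{eq:CR}, we arrive at
\begin{equation}\label{eq:fisher}
\frac n2-tI_t(x)\leq-a_t(x)+\frac1{2t}\int_0^ta_\tau(x)\,d\tau+\frac14b_t(x)+Ct\,.
\end{equation}

\medskip\noindent\emph{Step 2. Cancellation by symmetry.}
We claim that
\begin{equation}\label{eq:cancel}
\Bigl|\int\phi\,a_t\,d\m\Bigr|+\Bigl|\int\phi\,b_t\,d\m\Bigr|\leq Ct\,.
\end{equation}
Both integrals are finite sums of terms of the form
\[
J=\iint\Phi(x)\bigl(\gamma(y)-\gamma(x)\bigr)k(x,y)\,p_t(x,y)\,d\m(y)\,d\m(x)\,,
\]
where:
\begin{itemize}
\item $\gamma$ is an entry of $\tilde g$;
\item $\Phi$ is one of the functions $\phi H_{ij}$ or $\phi H_{ij}H_{kl}$;
\item $k=1$ or $k(x,y)=t^{-1}(\tilde u_i(y)-\tilde u_i(x))(\tilde u_j(y)-\tilde u_j(x))$.
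\end{itemize}
Each $\Phi$ is the product of $\chi$ and a smooth compactly supported function of $\tilde g$. Hence it is bounded, has compact support, and satisfies $\|\nabla\Phi\|_2\leq C$. The kernel $kp_t$ is symmetric, and $|k|\,p_t\leq C(1+\di^2/t)\,p_t\leq Cp_{2t}$ by the two-sided Gaussian bounds.

Exchanging $x$ and $y$ shows that $J$ is unchanged if $\Phi(x)$ is replaced by $\frac12(\Phi(x)-\Phi(y))$. For $h\in W^{1,2}(X)$ the spectral theorem gives
\[
\iint|h(x)-h(y)|^2p_{2t}(x,y)\,d\m\,d\m=2\bigl\langle h,(1-e^{2t\Delta^+})h\bigr\rangle\leq4t\,\|\nabla h\|_2^2\,.
\]
By the Cauchy--Schwarz inequality, $|J|\leq Ct\,\|\nabla\Phi\|_2\|\nabla\gamma\|_2\leq Ct$. This proves \eqref{eq:cancel}.

\medskip\noindent\emph{Step 3. Integration in time.}
By \eqref{eq:fisher} and \eqref{eq:cancel}, $\int\phi\,(\frac n2-tI_t)\,d\m\leq Ct$. Thus \eqref{eq:ode} yields
\[
\int\phi\,\Ent_t\,d\m\leq\int\phi\,\Ent_\tau\,d\m+Ct\qquad\text{for }0<\tau<t\,.
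\]
The Gaussian upper bound shows that $\Ent_\tau\leq C$ on $B_2(z)$. At a point $x$ with tangent cone $\R^n$, hence almost everywhere, we have $\Ent_\tau(x)\to0$ as $\tau\to0$. Indeed, the rescaled heat kernels and measures converge locally, and the Gaussian bounds control the tails. Fatou's lemma gives $\limsup_{\tau\to0}\int\phi\,\Ent_\tau\,d\m\leq0$, which completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bulk}}

\noindent\emph{Step 1. Covering the degenerate set.}
Let $B_s(z)$ be flat, and rescale so that it becomes $B_1(z)$. Let $\eps>0$ be small, depending only on $n$. If $\delta$ is small enough, (A3) provides a harmonic map $u\colon B_4(z)\to\R^n$ with $|\nabla u|\leq C$ and
\[
\int_{B_4(z)}\bigl(|g-\mathrm{Id}|+|\nabla g|^2\bigr)\,d\m\leq\eps\,.
\]
Call $x\in B_1(z)$ \emph{degenerate} if
\[
\int_{B_a(x)}|\nabla g|^2\,d\m>\eps^{1/2}a^{n-3/2}\qquad\text{for some }0<a\leq1/10\,.
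\]
If $x$ is not degenerate, then the reverse inequality holds, up to a factor $C$, for all $a\leq2$. If in addition $x$ is a Lebesgue point of $g$, we apply the Poincar\'e inequality on the balls $B_{2^{-j}}(x)$ and sum over $j$. This gives
\[
|g(x)-\mathrm{Id}|\leq C\eps+C\eps^{1/4}\sum_{j\geq0}2^{-j/4}\leq\frac14\,.
\]

By Vitali's lemma, the degenerate points are covered by countably many balls $B_{5a_i}(x_i)$, where $x_i\in B_1(z)$, $a_i\leq1/10$, the balls $B_{a_i}(x_i)$ are disjoint, and
\[
\sum_i(5a_i)^{n-3/2}\leq C\eps^{-1/2}\int_{B_4(z)}|\nabla g|^2\,d\m\leq C\eps^{1/2}\leq\frac12\,.
\]
These two requirements fix $\eps$, and hence $\delta$.

We return to the original scale and let $r\leq s$. Apply Lemma~\ref{lem:CR} in the rescaled space at time $r^2/(2s^2)$. Combining it with Lemma~\ref{lem:entropy} and $\Gamma_r\geq0$, we obtain
\begin{equation}\label{eq:rec}
\int_{B_s(z)}\Gamma_r\,d\m\leq Cs^{n-2}r^2+\sum_i\int_{B_{s_i}(x_i)}\Gamma_r\,d\m\,,\qquad\sum_is_i^{n-3/2}\leq\frac12s^{n-3/2}\,,
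\end{equation}
where $s_i=5a_is\leq s/2$. The balls $B_{s_i}(x_i)$ are flat by \eqref{eq:hered}.

\medskip\noindent\emph{Step 2. Iteration.}
Fix $r\in(0,1]$, and let $\Lambda$ be the supremum of
\[
s^{3/2-n}\,r^{-3/2}\int_{B_s(z)}\Gamma_r\,d\m
\]
over all flat balls in $X$. Since $\Gamma_r\leq1$, this expression is at most $C(s/r)^{3/2}$. Hence $\Lambda$ is finite, and balls with $s\leq r$ contribute at most $C$. Balls with $s\geq r$ contribute at most $C+\Lambda/2$, by \eqref{eq:rec}. Therefore $\Lambda\leq2C$. \qed

\section{Estimates where the space is close to a half-space}

By a \emph{model} we mean one of the pointed spaces $(\R^n_+,y)$ with $y\in\R^n_+$, or $(\R^n,0)$. The models form a compact set with respect to pointed Gromov--Hausdorff convergence. Fix a metric that induces this convergence.

\begin{definition}
A point $x\in X$ is \emph{$(\eps,s)$-good} if $(X,\di/s,x)$ has distance less than $\eps$ from some model.
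\end{definition}

If $(X,o)\in\X(n,v)$, $x\in B_3(o)$ and $s\leq1$, then $(X,\di/s,x)\in\X(n,c)$. We may therefore argue by compactness. Convergent sequences are always realized in a common ambient space.

\begin{lemma}\label{lem:bdry}
Let $(X_i,x_i)\in\X(n,v)$ converge to $(Y,y)$, and let $U\subset Y$ be an open set that is isometric to a relatively open subset of $\R^n_+$. Then every point of $U\cap\partial Y$ is a limit of points of $\partial X_i$, and no other point of $U$ is a subsequential limit of such points. In particular, if $(Y,y)$ is a model, then $\rho_i\to\rho$ locally uniformly, with values in $[0,\infty]$.
\end{lemma}

\begin{proof}
The first assertion follows from the convergence $\sigma_i\to\sigma$ in (A6), because $U\cap\partial Y$ lies in the support of $\sigma$. Suppose that $z_i\in\partial X_i$ and $z_i\to z\in U$ along a subsequence. Then $\D(z_i,s)\geq1/2$ for all $s$. By volume convergence the density of $\m$ at $z$ is at most $1/2$, so $z\in\partial Y$.
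\end{proof}

\begin{proposition}\label{prop:point}
For every $\eta>0$ there is $\eps=\eps(n,v,\eta)>0$ with the following property. Let $(X,o)\in\X(n,v)$ and $r\leq1$. If $x\in B_3(o)$ is $(\eps,r)$-good and $\rho(x)\geq\eta r$, then
\[
|Q_r(x)-F(\rho(x)/r)|\leq\eta
\]
for each of the three pairs $(Q,F)$.
\end{proposition}

\begin{proof}
After rescaling, it suffices to consider a sequence $(X_i,x_i)\in\X(n,c)$ that converges to a model $(Y,y)$, with $\rho_i(x_i)\geq\eta$. By Lemma~\ref{lem:bdry}, $\rho_i(x_i)\to a:=\rho(y)\in[\eta,\infty]$. We have to show that $Q_1(x_i)\to F(a)$.

\medskip\noindent\emph{Step 1. The easy cases.}
For $Q^0$ this is volume convergence, and for $Q^+$ it is the convergence of heat kernels in (A4). If $a=\infty$, the claim for $Q^-$ then follows from Lemma~\ref{lem:Q}.

\medskip\noindent\emph{Step 2. The Dirichlet kernel for $a<\infty$.}
We represent the effect of the boundary by a single layer potential, which can be transplanted to $X_i$. For a function $k$ on $[0,1]\times\partial Y$, put
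\[
S[k](t,z):=\int_0^t\int_{\partial Y}p_{t-\tau}(z,\xi)\,k(\tau,\xi)\,d\sigma(\xi)\,d\tau\,.
\]
In the half-space $Y$ we have $\|S[k]\|_\infty\leq C\|k\|_\infty$ and
\[
p_t(y,z)-p^-_t(y,z)=S[k_0](t,z)\,,\qquad k_0(\tau,\xi)=\frac a\tau\,(4\pi\tau)^{-n/2}e^{-|y-\xi|^2/(4\tau)}\,.
\]
Indeed, $k_0$ is the joint density of the time and place at which Brownian motion started at $y$ first hits $\partial Y$. In particular, $S[k_0](t,z)=p_t(y,z)$ for $z\in\partial Y$.

The function $k_0$ is continuous on $[0,1]\times\partial Y$ and vanishes at infinity. Given $\theta>0$, choose a compactly supported continuous function $k$ with $\|k-k_0\|_\infty\leq\theta$. Extend it continuously, with compact support, to the ambient space. Define $S_i$ on $[0,1]\times X_i$ by the same formula as $S[k]$, using the heat kernel $p^i$ and the boundary measure $\sigma_i$ of $X_i$.

By (A6) and the Gaussian bound,
\[
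\int p^i_{t-\tau}(z,\xi)\,|k(\tau,\xi)|\,d\sigma_i(\xi)\leq C_k\,(t-\tau)^{-1/2}\,,
\]
uniformly in $i$ and $z$. Hence $S_i$ is bounded and continuous, and it vanishes at $t=0$. It solves the heat equation in $X_i\setminus\partial X_i$. The same bound, together with the convergence of $p^i$ and of $\sigma_i$, shows that $S_i(t_i,z_i)\to S[k](t,z)$ whenever $t_i\to t$ and $z_i\to z$.

By the Gaussian bound, both $S_i(t,z)$ and $p^i_t(x_i,z)$ are uniformly small when $z$ is far from $x_i$. Since $\rho_i(x_i)\geq\eta$, the kernel $p^i_t(x_i,z)$ is also uniformly small for $z\in\partial X_i$ and small $t$. Using Lemma~\ref{lem:bdry}, we conclude that
\[
\limsup_{i\to\infty}\ \sup_{0<t\leq1,\ z\in\partial X_i}|p^i_t(x_i,z)-S_i(t,z)|\leq C\theta\,.
\]
The maximum principle (A5) now gives
\[
\limsup_{i\to\infty}\bigl|p^i_1(x_i,x_i)-p^{i,-}_1(x_i,x_i)-S[k_0](1,y)\bigr|\leq C\theta\,.
\]
As $\theta$ is arbitrary, $p^{i,-}_1(x_i,x_i)\to p^-_1(y,y)$, which is the claim.
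\end{proof}

\begin{lemma}\label{lem:layer}
For every $L\geq1$ there is $\eps=\eps(n,v,L)>0$ with the following property. Let $(X,o)\in\X(n,v)$ and $s\leq1$, and let $x\in B_3(o)$ be $(\eps,s)$-good. If $\psi$ is $s^{-1}$-Lipschitz, $|\psi|\leq1$, and $\psi$ is supported in $B_{4s}(x)$, then
\[
\biggl|\frac Ls\int\psi\,F(L\rho/s)\,d\m-\overline F\int\psi\,d\sigma\biggr|\leq\frac{C(n)}L\,s^{n-1}\,.
\]
\end{lemma}

\begin{proof}
We may take $s=1$. Consider spaces converging to a model. After passing to a subsequence, the functions $\psi$ converge uniformly. By Lemma~\ref{lem:bdry} and the convergence of $\m$ and $\sigma$, both integrals converge. It is therefore enough to prove the inequality in the models, with half the constant. In $\R^n$ both terms vanish. In $\R^n_+$ their difference is
\[
\int_{\R^n_+}\bigl(\psi(y',y_n)-\psi(y',0)\bigr)\,LF(Ly_n)\,dy\,,
\]
which in absolute value is at most $C(n)\int_0^\infty y_n\,L|F(Ly_n)|\,dy_n\leq C(n)/L$.
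\end{proof}

\section{The size of the set of good points}

Throughout this section $(X,o)\in\X(n,v)$.

\begin{proposition}\label{prop:good}
For $\eps>0$ and $0<s\leq1$ there is a Borel set $Z_{\eps,s}$ with $\m(Z_{\eps,s})\leq C(n,v,\eps)\,s^{3/2}$ such that every point of $B_3(o)\setminus Z_{\eps,s}$ is $(\eps,s)$-good.
\end{proposition}

\begin{proof}
We claim that the following holds for some $\eta=\eta(n,v,\eps)$. Suppose that $x\in B_3(o)$, and that for some $b\in[s/\eta,\eta]$ the ball $B_b(x)$ is $\eta b$-close to the ball of radius $b$ about the origin in $\R^n$ or in $\R^n_+$. Then $x$ is $(\eps,s)$-good. The proposition follows from this claim and (A7) with $r=s/\eta$.

To prove the claim, consider a sequence of such configurations with $\eta_i\to0$, so that $b_i\to0$ and $s_i/b_i\to0$. We show that a subsequence of $(X_i,\di/s_i,x_i)$ converges to a model.

Suppose first that the balls are close to Euclidean balls. Then $\D(x_i,b_i/2)\to0$ by volume convergence. By monotonicity, $\D(x_i,Rs_i)\to0$ for every $R$. By (A2)(a), the limit is $\R^n$.

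Suppose next that they are close to half-balls. Let $z_i\in\partial X_i$ be a point nearest to $x_i$, and put $\rho_i=\di(x_i,z_i)$. Lemma~\ref{lem:bdry} shows that $\rho_i/b_i\to0$, and hence $\D(z_i,b_i/2)\to1/2$. By monotonicity and (A2)(b),
\[
(X_i,\di/r_i,z_i)\to(\R^n_+,0)\qquad\text{whenever }r_i/b_i\to0\,.
\]
If $\rho_i/s_i$ is bounded along a subsequence, the choice $r_i=s_i$ finishes the proof. Otherwise we take $r_i=\rho_i$. By Lemma~\ref{lem:bdry}, a subsequence of the points $x_i$ then converges to a point at distance $1$ from $\partial\R^n_+$. Thus $\D(x_i,\rho_i/2)\to0$. Since $s_i/\rho_i\to0$, we conclude as in the first case.
\end{proof}

For $s\leq s_0$ let
\[
N_s:=\{x\in B_3(o):B_s(x)\text{ is not flat}\}\,.
\]
This is an open set, and it increases with $s$.

\begin{proposition}\label{prop:global}
For $0<s\leq s_0$ and $0<r\leq1$,
\[
\m(N_s)\leq Cs\qquad\text{and}\qquad\int_{B_1(o)\setminus N_s}\Gamma_r\,d\m\leq Cs^{-1/2}r^{3/2}\,.
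\]
\end{proposition}

\begin{proof}
\emph{Step 1. The measure of $N_s$.}
There is $\eps_0=\eps_0(n,v)$ such that $B_s(x)$ is flat whenever $x\in B_3(o)$ is $(\eps_0,s)$-good and $\rho(x)\geq30s$. Indeed, in a model $(Y,y)$ with $\rho(y)\geq30$, every ball $B_{20}(y')$ with $|y'-y|\leq2$ is Euclidean. So the assertion follows from Lemma~\ref{lem:bdry}, volume convergence and the choice of $s_0$. Consequently
\[
N_s\subset Z_{\eps_0,s}\cup\{\rho<30s\}\,,
\]
and the first bound follows from Proposition~\ref{prop:good} and (A6).

\medskip\noindent\emph{Step 2. Summation over scales.}
Put $s_j=2^{-j}s_0$. Let $E_j$ be the set of $x\in B_1(o)$ for which $j$ is the smallest index such that $B_{s_j}(x)$ is flat. Choose a maximal $s_j$-separated subset $\{x_k\}$ of $E_j$. The flat balls $B_{s_j}(x_k)$ cover $E_j$.

We claim that there are at most $Cs_j^{1-n}$ of them. For $j\leq1$ this is clear. For $j\geq2$ the ball $B_{2s_j}(x_k)$ is not flat. By \eqref{eq:hered}, the disjoint balls $B_{s_j/2}(x_k)$ are then contained in $N_{4s_j}$. Each has measure at least $cs_j^n$, so the claim follows from Step 1.

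Proposition~\ref{prop:bulk} now gives
\[
\int_{E_j}\Gamma_r\,d\m\leq Cs_j^{1-n}\,s_j^{n-3/2}r^{3/2}=Cs_j^{-1/2}r^{3/2}\,.
\]
The set $B_1(o)\setminus N_s$ is covered by the sets $E_j$ with $s_j>s/2$. Summing the geometric series proves the second bound.
\end{proof}

\section{Proof of Theorems~\ref{thm:L1} and~\ref{thm:tube}}

By the tube estimate in (A6) and the layer cake formula, for $R\geq1$ and $r\leq1$,
\begin{equation}\label{eq:far}
\int_{B_3(o)\cap\{\rho\geq Rr\}}e^{-\rho^2/(6r^2)}\,d\m\leq\frac{Cr}R\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:L1}]
Let $R\geq1$, $\eta\in(0,1)$ and $r\leq s_0/R$. Let $\eps'=\eps(n,v,\eta)$ be given by Proposition~\ref{prop:point}. We divide $B_1(o)$ into
\begin{align*}
X_{\rm bulk}&:=B_1(o)\setminus N_{Rr}\,,\\
X_{\rm bad}&:=B_1(o)\cap N_{Rr}\cap\bigl(Z_{\eps',r}\cup\{\rho<\eta r\}\bigr)\,,\\
X_{\rm good}&:=\bigl(B_1(o)\cap N_{Rr}\bigr)\setminus X_{\rm bad}\,.
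\end{align*}

On $X_{\rm bulk}$ we have $\rho\geq Rr$. Lemma~\ref{lem:Q}, Proposition~\ref{prop:global} and \eqref{eq:far} give
\[
\int_{X_{\rm bulk}}\bigl(|Q_r|+|F(\rho/r)|\bigr)\,d\m\leq C\bigl(R^{-1/2}r+r^2\bigr).
\]
On $X_{\rm bad}$ the integrand is bounded by $C$, and
\[
\m(X_{\rm bad})\leq C\eta r+C(n,v,\eta)\,r^{3/2}
\]
by (A6) and Proposition~\ref{prop:good}. On $X_{\rm good}$ the integrand is at most $\eta$ by Proposition~\ref{prop:point}, and $\m(X_{\rm good})\leq CRr$ by Proposition~\ref{prop:global}. Altogether,
\[
\frac1r\int_{B_1(o)}|Q_r-F(\rho/r)|\,d\m\leq CR^{-1/2}+CR\eta+C(n,v,\eta)\,r^{1/2}\,.
\]
We choose first $R$ large, then $\eta$ small, and finally $r_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tube}]
Let $L\geq1$ and $s=Lr\leq1/10$, and let $\eps'=\eps(n,v,L)$ be given by Lemma~\ref{lem:layer}. Choose a maximal $s$-separated subset $\{x_k\}$ of $B_1(o)$. By a partition of unity we write $\varphi=\sum_k\varphi_k$, where $\varphi_k$ is $C/s$-Lipschitz and supported in $B_{2s}(x_k)$, and $\sum_k|\varphi_k|\leq1$. Put
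\[
e_k:=\frac1r\int\varphi_k\,F(\rho/r)\,d\m-\overline F\int\varphi_k\,d\sigma\,.
\]
We distinguish three kinds of indices.

If $\rho\geq s$ on $B_{2s}(x_k)$, then this ball carries no $\sigma$-measure. By \eqref{eq:far}, such indices contribute at most $C/L$ in total.

For the remaining indices, the disjoint balls $B_{s/2}(x_k)$ lie in $\{\rho<5s\}$, so there are at most $Cs^{1-n}$ of them. If $B_{s/2}(x_k)$ contains an $(\eps',s)$-good point, then $|e_k|\leq Cs^{n-1}/L$ by Lemma~\ref{lem:layer}. Such indices also contribute at most $C/L$.

Otherwise $B_{s/2}(x_k)\subset Z_{\eps',s}$. By Proposition~\ref{prop:good} there are at most $C(n,v,L)\,s^{3/2-n}$ such indices, and for each of them $|e_k|\leq CLs^{n-1}$ by (A6). Hence
\[
\sum_k|e_k|\leq\frac CL+C(n,v,L)\,r^{1/2}\,.
\]
We choose first $L$ large and then $r_0$ small.
\end{proof}

\appendix

\section{A toolbox for noncollapsed RCD spaces}

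We record the known results used above. Unless another curvature bound is specified, $X$ is a noncollapsed $\RCD(-(n-1),n)$ space. Closeness of balls is meant in the Gromov--Hausdorff sense.

\medskip\noindent\textbf{(A1) Volume.}
Let $V(s)$ be the volume of a ball of radius $s$ in $n$-dimensional hyperbolic space, and put
\[
\D(x,s):=1-\frac{\m(B_s(x))}{V(s)}\,.
\]
Then $\D(x,s)\in[0,1]$ is nondecreasing in $s$, and $\D(x,s)\geq1/2$ for $x\in\partial X$. At almost every point the tangent cone is $\R^n$. The class $\X(n,v)$ is compact under pointed Gromov--Hausdorff convergence, and along convergent sequences the measures $\m$ converge weakly. See \cite{DPG} and \cite[Section 1.1]{BNS}. The space is locally doubling and supports a local Poincar\'e inequality \cite{Rajala}.

\medskip\noindent\textbf{(A2) Volume rigidity.}
For every $\eps>0$ there is $\delta'=\delta'(n,\eps)>0$ such that the following holds in every noncollapsed $\RCD(-\delta',n)$ space.
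\begin{enumerate}[label=(\alph*)]
\item If $\m(B_1(x))\geq\omega_n-\delta'$, then $B_{1/2}(x)$ is $\eps$-close to $B_{1/2}(0)\subset\R^n$ \cite[Theorem 1.5]{DPG}.
\item If $x\in\partial X$ and $\m(B_1(x))\geq\omega_n/2-\delta'$, then $B_{1/2}(x)$ is $\eps$-close to $B_{1/2}(0)\subset\R^n_+$ \cite[Remark 1.3 and Section 8]{BNS}.
\end{enumerate}

\medskip\noindent\textbf{(A3) Splitting maps.}
For every $\eps>0$ there is $\delta'=\delta'(n,\eps)>0$ with the following property. If $X$ is a noncollapsed $\RCD(-\delta',n)$ space and $\m(B_{20}(z))\geq(1-\delta')\,\omega_n20^n$, then there is a harmonic map $u\colon B_4(z)\to\R^n$ with $|\nabla u|\leq C(n)$ and
\[
\int_{B_4(z)}\bigl(|g-\mathrm{Id}|+|\Hess u|^2\bigr)\,d\m\leq\eps\,.
\]
This is (A2)(a) combined with \cite[Section 3]{BNS}. The Gram matrix $g$ is a Sobolev function, with $|\nabla g|\leq C(n)|\Hess u|$ \cite{Gigli18}.

\medskip\noindent\textbf{(A4) The heat kernel.}
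The kernel $p_t$ is continuous and symmetric, and $\int p_t(x,\cdot)\,d\m=1$. By \cite{JLZ}, for $0<t\leq2$ and with $C=C(n)$,
\[
\frac{e^{-\di(x,y)^2/(3t)}}{C\,\m(B_{\sqrt t}(x))}\leq p_t(x,y)\,,\qquad p_t(x,y)+\sqrt t\,|\nabla_yp_t(x,y)|\leq\frac{C\,e^{-\di(x,y)^2/(5t)}}{\m(B_{\sqrt t}(x))}\,.
\]
The Li--Yau type Harnack inequality \cite{GM,Jiang} gives a constant $A=A(n)$ such that, for $0<s<t\leq1$,
\begin{equation}\label{eq:harnack}
p_s(x,z)\leq\Bigl(\frac ts\Bigr)^{n/2}\exp\Bigl(At+e^{At}\frac{\di(y,z)^2}{4(t-s)}\Bigr)\,p_t(x,y)\,.
\end{equation}
The function $t\mapsto\int p_t\log p_t\,d\m$ is locally absolutely continuous with derivative $-I_t$ \cite{AGS}. The Laplacian comparison $\Delta\di(x,\cdot)^2\leq2n+C(n)\di(x,\cdot)^2$ \cite{Gigli15} and Gronwall's lemma give
\begin{equation}\label{eq:moment}
\int p_t(x,y)\,\di(x,y)^2\,d\m(y)\leq2nt+C(n)t^2\qquad\text{for }0<t\leq1\,.
\end{equation}
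Along a convergent sequence in $\X(n,v)$ one has $p^i_{t_i}(x_i,y_i)\to p_t(x,y)$ whenever $t_i\to t>0$, $x_i\to x$ and $y_i\to y$ \cite[Theorem 3.3]{AHT}.

\medskip\noindent\textbf{(A5) The maximum principle.}
We have $0\leq p^-_t\leq p_t$. Let $w$ be a bounded continuous function on $[0,1]\times X$ that vanishes at $t=0$ and solves the heat equation in $X\setminus\partial X$. Then, for $x,z\notin\partial X$ and $0<t\leq1$,
\[
|p_t(x,z)-p^-_t(x,z)-w(t,z)|\leq\sup_{0<\tau\leq t,\ \xi\in\partial X}|p_\tau(x,\xi)-w(\tau,\xi)|\,.
\]
Indeed, let $W$ be the diffusion generated by $\Delta^+$ and $T$ its hitting time of $\partial X$. By the Dynkin--Hunt formula and optional stopping (see \cite{FOT} for the diffusion and its part on an open set), the expression in absolute values on the left equals
\[
\mathbb E_z\bigl[p_{t-T}(x,W_T)-w(t-T,W_T)\,;\,T<t\bigr].
\]

\medskip\noindent\textbf{(A6) The boundary.}
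Let $(X,o)\in\X(n,v)$, $x\in B_3(o)$ and $0<s\leq1$. By \cite[Theorem 1.4]{BNS} and a covering argument,
\[
\sigma(B_s(x))\leq Cs^{n-1}\,,\qquad\m\bigl(B_3(o)\cap\{\rho<s\}\bigr)\leq Cs\,.
\]
The second bound extends trivially to $s>1$. The measures $\sigma$ converge weakly along convergent sequences in $\X(n,v)$ \cite[Theorem 1.8]{BNS}. If $\partial X\neq\emptyset$, then $\sigma(X)>0$ \cite[Theorem 1.2]{BNS}.

\medskip\noindent\textbf{(A7) Quantitative stratification.}
Let $(X,o)\in\X(n,v)$, $0<\eta<1/2$ and $r>0$. Outside a Borel set of measure at most $C(n,v,\eta)\,r^{3/2}$, every $x\in B_3(o)$ admits a radius $b\in[r,\eta]$ such that $B_b(x)$ is $\eta b$-close to the ball of radius $b$ about the origin in $\R^n$ or in $\R^n_+$.

This is the volume bound for the effective $(n-2)$-dimensional stratum \cite[Theorem 2.4]{ABS} (see also \cite[Section 6]{MoSe}), applied to $(X,\di/\eta)$ with a smaller closeness parameter. The comparison spaces there are products of $\R^{n-1}$ with a metric cone. By compactness and the splitting theorem, only the line and the half-line need to be considered for the cone.

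\end{document}
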